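\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theor}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{defin}{Definition}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sO}{\mathsf O}
\newcommand{\sD}{\mathsf D}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\sB}{\mathsf B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sU}{\mathsf U}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sM}{\mathsf M}
\newcommand{\ph}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Med}{\operatorname{Med}}

\title{Circuit Calculus and the Universality of\\
Planar $\phi^4$ Graph Hypersurfaces}
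\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove two universality theorems for the number of points, over finite
fields, of the hypersurfaces defined by Kirchhoff spanning tree polynomials.
The first says that the counting function of any scheme of finite type over
$\ZZ$ is a linear combination, with rational function coefficients, of those
of planar graphs of maximum degree three. The second says the same for the
planar primitive divergent graphs of $\phi^4$ theory. Thus the theorem by
which Belkale and Brosnan refuted Kontsevich's conjecture survives when
planarity, the $\phi^4$ degree bound and the absence of subdivergences are
all imposed at once. The proofs are constructive, and rest on the
matrix-tree theorem and on linear identities between electrical circuits
over a finite field.
\end{abstract}

\section{Introduction}

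The matrix-tree theorem expresses the Kirchhoff polynomial
\[
\Psi_G(x)=\sum_{T\ \text{spanning tree}}\ \prod_{e\notin T}x_e
\]
of a graph $G$ as a determinant or, equivalently, as a Berezin
integral~\cite{Abdesselam}. This polynomial is also the denominator of the
parametric Feynman integral of $G$. Prompted by the multiple zeta values
found in such integrals, Kontsevich conjectured in 1997 that
\[
N_G(q)=\#\{x\in\FF_q^{E(G)}:\Psi_G(x)\neq0\}
\]
is always a polynomial in $q$. Stanley~\cite{Stanley} proved this for several
families, and Stembridge~\cite{Stembridge} for all graphs with at most twelve
edges. Belkale and Brosnan~\cite{BB} then showed that it fails as badly as it
can: once the polynomials $q^n-q$ are inverted, the functions $N_G$ span,
over $\ZZ[q]$, the counting functions of \emph{all} schemes of finite type
over $\ZZ$. Some inversion is needed~\cite{AM1}.

The graphs of Belkale and Brosnan are far from those which motivated the
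conjecture. They have vertices of very large degree, whereas the graphs of
$\phi^4$ theory have degree at most four. The graphs which carry a convergent
period are moreover \emph{primitive divergent}~\cite{BEK,Census}, and the
ones which survive in the 't~Hooft limit are planar. Doryn~\cite{Doryn} and
Schnetz~\cite{SchnetzFq} found primitive $\phi^4$ graphs whose counting
function is not a polynomial. Brown and Schnetz~\cite{K3} found one governed
by a K3 surface, and also gave a planar counterexample; see
also~\cite{BD}. On the other hand, the extensive computations of the $c_2$
invariant in~\cite{Modular,Geometries}, which captures the lowest nontrivial
term of $N_G$, show a remarkably short list of geometries in $\phi^4$ theory.
One is left with the question of whether the physical graphs are universal,
or whether they select a special class of varieties. To our knowledge it has
not been settled before, even for the class of all planar graphs.

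We will show that they are universal. There is a nonzero polynomial $P$ with
the following property. For every scheme $V$ of finite type over $\ZZ$, there
are planar primitive $\phi^4$ graphs $G_1,\ldots,G_r$, polynomials
$a_i\in\ZZ[q]$ and an integer $k\ge0$ such that
\begin{equation}
P(q)^k\,|V(\FF_q)|=\sum_{i=1}^r a_i(q)\,N_{G_i}(q)
\label{universal}
\end{equation}
for all prime powers $q$. In particular, up to a Tate twist, every
irreducible Galois representation in the cohomology of a smooth projective
variety over $\QQ$ occurs in the hypersurface complement of such a graph.

In Section 2 we set up a calculus of circuits over $\FF_q$. Treating a
circuit as a linear relation between potentials and currents is classical
(see~\cite{BF}), and the series and parallel rules for $N_G$ are
known~\cite{Stembridge,AM2,K3}. What we exploit is the \emph{failure} of the
star-triangle transformation on a hyperplane, which produces an ideal
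transformer. In Section 3 we show that a linear combination of planar
circuits of transformers acts as two crossing wires. We deduce
(\ref{universal}) for planar graphs of maximum degree three, with
$P=q(q-1)(q-2)$. Like~\cite{BB}, we encode equations by von Staudt's
constructions, as in Mn\"ev's theorem~\cite{Mnev}, but our proof does not use
the results of these two papers. In Section 4 we pass to primitive graphs.
The difficulty there is that one may not insert a two-terminal gadget in an
edge, as is usual in interpolation arguments~\cite{Vadhan}, since this
creates a subdivergence. The only place where it can be done is next to the
external legs. We show that this freedom reproduces itself, and can be
carried across an edge into every face of the graph.

Our theorems concern the full counting function. They say nothing about the
period or the $c_2$ invariant of an individual graph, so they do not conflict
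with the observations of~\cite{Modular,Geometries}. They are also empty at
the finitely many zeros of $P$, among which is $q=2$. The graphs we build
are large and their completions have three-vertex cuts; it would be
interesting to know whether such cuts can be avoided.

\section{Circuit calculus over a finite field}

Throughout the paper $\FF=\FF_q$ and
\[
u=q-1 .
\]

\begin{defin}
A \emph{relation} on a nonempty finite set $T$ of terminals is a linear
subspace of $\{(\ph,\iota)\in\FF^T\times\FF^T:\sum_t\iota_t=0\}$ which
contains $((1,\ldots,1),0)$. A \emph{circuit} consists of a finite set of
vertices and a finite set of elements. Each element carries a relation, and
each of its terminals is attached to a vertex.
\end{defin}

A \emph{solution} of a circuit assigns a potential $\ph$ to each vertex and a
current $\iota$ to each terminal of each element. It must satisfy the
relations of all the elements, and the currents must add up to zero at each
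vertex. Such a \emph{closed} circuit is \emph{regular} if in every solution
the potential is constant and the currents vanish.

In an \emph{open} circuit some vertices are declared to be terminals, and the
others are called inner. The currents need not add up to zero at a terminal.
The potentials and total currents at the terminals are the \emph{boundary
values} of the solution, and they form a relation. An open circuit is
\emph{regular} if its solutions are determined by their boundary values.

\begin{prop}\label{subst}
Let $\mathcal C$ be a circuit, and let $\mathcal C'$ be obtained by replacing
one element by an open circuit $\mathcal A$ with the same relation. Then
$\mathcal C'$ is regular if and only if $\mathcal C$ and $\mathcal A$ are. If
$\mathcal C$ is open, then $\mathcal C$ and $\mathcal C'$ have the same
relation.
\end{prop}

\begin{proof}
The solutions of $\mathcal C'$ map onto those of $\mathcal C$. The kernel
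consists of the solutions of $\mathcal A$ with zero boundary values.
\end{proof}

A \emph{law} is a formal linear combination of relations on the same
terminals. If the elements of a circuit carry laws, we expand multilinearly
and discard the terms which are not regular. For an open circuit, the sum of
the relations of the remaining terms is a law. For a closed circuit, the sum
of their coefficients is a number, the \emph{value} of the circuit. By
Proposition~\ref{subst}, one may replace any open subcircuit by its law.

On two terminals, the \emph{resistor} $x\in\FF$ is the relation
$\ph_1-\ph_2=x\iota_1$. The \emph{short} $\sS$ is the resistor $0$, the
\emph{gap} $\sO$ is the relation $\iota=0$, and the \emph{edge} $\sE$ is the
sum of all $q$ resistors. We regard a graph as a circuit by putting $\sE$ on
each of its edges.

\begin{prop}
The value of a graph $G$ is $N_G(q)$.
\end{prop}

\begin{proof}
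Fix the resistances $x_e$ and set the potential of one vertex to zero. Let
$B$ be the incidence matrix without the row of that vertex, and
$X=\operatorname{diag}(x_e)$. The equations of the circuit have determinant
\[
\det\begin{pmatrix}X&-B^{\rm t}\\ B&0\end{pmatrix}
=\det X\,\det(BX^{-1}B^{\rm t})=\Psi_G(x).
\]
This is an identity of polynomials, by the matrix-tree theorem
(see~\cite[Theorem 1]{Abdesselam}).
\end{proof}

We write $A\cdot A'$ and $A\parallel A'$ for series and parallel composition.
Their units are $\sS$ and $\sO$ respectively, and
\begin{equation}
\begin{gathered}
\sE\cdot\sE=q\sE,\qquad \sE\cdot\sO=q\sO,\qquad \sO\cdot\sO=0,\qquad
\sE\parallel\sS=u\sS,\qquad \sS\parallel\sS=0,\\
\sD:=\sE\parallel\sE=(q-2)\sE+q\sS+u\sO .
\end{gathered}
\label{serpar}
\end{equation}
To check the last formula, note that among the pairs of resistances
$(x,x')\neq(0,0)$ there are $2u$ which give a short, $u$ which give a gap,
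and $q-2$ which give any prescribed nonzero resistance.

\begin{prop}\label{twoterm}
The law of a two-terminal circuit made of elements $\sE,\sS,\sO$ is a linear
combination of $\sE,\sS,\sO$.
\end{prop}

\begin{proof}
Consider a regular term. There are two more unknowns than equations, so its
relation has dimension at least two. Any two solutions satisfy
$\sum_t(\ph_t\iota'_t-\ph'_t\iota_t)=0$ at the terminals, because this holds
for each element. Hence the dimension is exactly two, and the relation is a
resistor or the gap. Multiplying all resistances by a nonzero scalar shows
that all nonzero resistors occur equally often.
\end{proof}

If $K\subset\FF^T$ is a subspace containing the constants, the relation
$K\times K^\perp$ is called a \emph{constraint}. We denote it by independent
equations for $K$, placed between brackets. Thus $\sS=[\ph_1=\ph_2]$.

\begin{prop}\label{constr}
A circuit of constraints is regular if and only if all its equations together
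are linearly independent and determine the inner potentials from those of the
terminals (for a closed circuit: force the potential to be constant). Its
relation is then the constraint obtained by eliminating the inner potentials.
\end{prop}

\begin{proof}
Potentials and currents decouple. A choice of currents is a linear
combination of the equations, and the total current at a vertex is the
coefficient of its potential in that combination.
\end{proof}

We need four laws on three terminals. The \emph{junction} is
$\sJ=[\ph_1=\ph_2=\ph_3]$. The law $\sY$ is a junction with an edge in series
at terminal $3$. The law $\Delta$ is that of a triangle of edges. The
\emph{transformer} is
\[
\sT=\sum_a\,[a_1\ph_1+a_2\ph_2+a_3\ph_3=0],
\]
where $a$ runs over the $q+1$ nonzero vectors, up to scale, with
$a_1+a_2+a_3=0$. An edge attached in series at a terminal is called a
\emph{leg}. We write $Z\equiv Z'$ if two laws become equal when legs are
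attached at terminals $1$ and $2$.

\begin{prop}\label{startri}
{\bf The star-triangle identity.} One has
\begin{equation}
\Delta\equiv u\,(q\sJ+u\sY+\sT).
\label{st2}
\end{equation}
If legs are attached at all three terminals, then $\sT$ may be replaced by
$u^{-1}\Delta-q^2\sJ$.
\end{prop}

\begin{proof}
Let $x_k$ be the resistance opposite to terminal $k$, and
$s=x_1+x_2+x_3$. If $s\ne0$, the triangle is regular and has the relation of
the star with resistances $r_k=x_{k+1}x_{k+2}/s$ (indices modulo $3$). The
legs absorb $r_1$ and $r_2$. The value $r_3=0$ occurs $(2q-1)u$ times and
every other value $u^2$ times. This gives $uq\sJ+u^2\sY$.

Suppose $s=0$. If $x=0$ the triangle is not regular. Otherwise the currents
$j_k$ around the triangle form the plane $\sum x_kj_k=0$, which contains
$(1,1,1)$. The terminal currents are the differences of the $j_k$, so they
are of the form $\iota=\lambda x$. The choice $j=(1,1,1)$ gives $\iota=0$ and
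a nonconstant potential with $\sum x_k\ph_k=0$. So the triangle is regular,
and its relation is $\iota=\lambda x$, $\sum x_k\ph_k=c\lambda$ for some
constant $c$. Legs of resistances $r_1,r_2$ add $r_1x_1^2+r_2x_2^2$ to $c$.
As $(x_1,x_2)\neq(0,0)$, they absorb $c$. This gives $u\sT$.

Finally, a third leg makes $\sY$ equal to $q\sJ$, and $q+uq=q^2$.
\end{proof}

\section{A universality theorem for planar graphs}

\begin{defin}
Let $P\in\ZZ[q]$ be nonzero. A class of graphs is \emph{universal with
denominator $P$} if every scheme $V$ of finite type over $\ZZ$ satisfies an
identity \eqref{universal} with all $G_i$ in the class.
\end{defin}

It is enough to write $|V(\FF_q)|$, whenever $P(q)\neq0$, as a linear
combination of the $N_G(q)$ with coefficients in $\ZZ[q,1/P]$. From now on
\emph{combination} means such a linear combination, in which the circuits and
the coefficients do not depend on $q$. In this section $P=q(q-1)(q-2)$.

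\begin{theor}\label{planar}
The planar graphs of maximum degree at most three are universal with
denominator $q(q-1)(q-2)$.
\end{theor}

Call a law on cyclically ordered terminals \emph{planar} if it is a
combination of laws of circuits which are made of shorts and transformers,
and which are drawn in a disc without crossings, with the terminals in that
order on the boundary. A circuit drawn in this way whose elements carry
planar laws has a planar law. On four terminals $1,2,3,4$, in this cyclic
order, we define
\[
\Pi=\sum_{a\in\FF}\,[\ph_4-\ph_1=a(\ph_3-\ph_2)],\qquad
\sX=[\ph_1=\ph_3,\ \ph_2=\ph_4].
\]

\begin{lemma}\label{crossing}
The laws $\Pi$ and $\sX$ are planar.
\end{lemma}

\begin{proof}
On three terminals $x,y,z$, the law
$\sum_{a\in\FF}[\ph_z=\ph_x+a(\ph_y-\ph_x)]$ is $\sT$ minus a short between
$x$ and $y$. Its terms $a=0$ and $a=1$ are shorts too. So it is planar, with
or without these two terms. In the first two steps we use only such elements.
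Each of them defines a new potential from earlier ones, so all terms are
regular. Parameters run over $\FF$ unless stated otherwise.

\smallskip\noindent\emph{Step 1.} Put
\[
[b,c]=[\ph_3-\ph_1=b(\ph_2-\ph_1),\ \ph_4-\ph_1=c(\ph_2-\ph_1)],
\]
and $\sU=\sum_{b,c}[b,c]$, $\sH=\sum_c[0,c]$. With one inner vertex $0$, the
three elements
\begin{gather*}
\ph_0=\ph_1+a(\ph_2-\ph_1)\quad(a\neq0,1),\\
\ph_3=\ph_2+b'(\ph_0-\ph_2),\qquad \ph_4=\ph_1+c'(\ph_0-\ph_1)
\end{gather*}
form a planar circuit with law $(q-2)\sU$. The two elements
\[
\ph_3=\ph_1+b(\ph_2-\ph_1)\quad(b\neq0),\qquad \ph_4=\ph_1+c'(\ph_3-\ph_1)
\]
form a planar circuit with law $\sU-\sH$. Hence $\sU$ and $\sH$ are planar.
So is $\sH'=\sum_b[b,1]$, which is a mirror image of $\sH$.

\smallskip\noindent\emph{Step 2.} Consider the constraints
$[\ph_4=\ph_1+b(\ph_2-\ph_1)+c(\ph_3-\ph_1)]$. The planar circuit
\begin{gather*}
\ph_y=\ph_2+b'(\ph_1-\ph_2),\qquad \ph_z=\ph_2+c'(\ph_3-\ph_2),\\
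\ph_4=\ph_y+a(\ph_z-\ph_y)\quad(a\ne0,1)
\end{gather*}
produces each of them $q-2$ times. The planar circuit
\[
\ph_y=\ph_2+b'(\ph_3-\ph_2),\qquad \ph_4=\ph_1+a(\ph_y-\ph_1)\quad(a\neq0)
\]
produces exactly once each of those with $b+c\neq0$. The sum of those with
$b+c=0$ is $\Pi$, which is therefore planar.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[fill=black!10] (0,4.3)--(-4,0)--(0,2.5)--(4,0)--cycle;
\draw[fill=black!10] (-4,0)--(-1.3,0.9)--(0,0)--(-1.3,-0.9)--cycle;
\draw[fill=black!10] (4,0)--(1.3,0.9)--(0,0)--(1.3,-0.9)--cycle;
\draw[fill=black!22] (0,0)--(1.3,0.9)--(0,2.5)--(-1.3,0.9)--cycle;
\draw[fill=black!22] (0,0)--(1.3,-0.9)--(0,-2.5)--(-1.3,-0.9)--cycle;
\node at (0,3.5) {$\sH$};
\node at (-1.8,0) {$\sH$};
\node at (1.8,0) {$\sH$};
\node at (0,1.3) {$\Pi$};
\node at (0,-1.3) {$\Pi$};
\foreach \p in {(0,4.3),(-4,0),(4,0),(0,-2.5),(0,2.5),(0,0),
(-1.3,0.9),(-1.3,-0.9),(1.3,0.9),(1.3,-0.9)} \fill \p circle (2pt);
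\node[above] at (0,4.3) {$1$};
\node[left] at (-4,0) {$2$};
\node[below] at (0,-2.5) {$3$};
\node[right] at (4,0) {$4$};
\node[above] at (0,2.5) {$1'$};
\node[above] at (0,0.05) {$2'$};
\node[above left] at (-1.25,0.85) {$y$};
\node[below left] at (-1.25,-0.85) {$y'$};
\node[above right] at (1.25,0.85) {$z$};
\node[below right] at (1.25,-0.85) {$z'$};
\end{tikzpicture}
\caption{The circuit of Step 3}
\end{figure}

\smallskip\noindent\emph{Step 3.} The laws $\sH$ and $\Pi$ remain planar if
their parameter is required to be nonzero, since the omitted term consists of
noncrossing shorts. The circuit of Figure 1 therefore has a planar law. Its
five elements, with their terminals in order, are
\[
\begin{array}{lll}
\sH(1,2,1',4): & \ph_{1'}=\ph_1, & \ph_4-\ph_1=c\,(\ph_2-\ph_1),\\[2pt]
\sH(z,2',z',4): & \ph_{z'}=\ph_z, & \ph_4-\ph_z=t\,(\ph_{2'}-\ph_z),\\[2pt]
\Pi(2',z,1',y): & & \ph_y-\ph_{2'}=\alpha\,(\ph_{1'}-\ph_z),\\[2pt]
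\sH(2,y,2',y'): & \ph_{2'}=\ph_2, &
\ph_{y'}-\ph_2=\beta\,(\ph_y-\ph_2)\quad(\beta\neq0),\\[2pt]
\Pi(z',2',y',3): & &
\ph_3-\ph_{z'}=\gamma\,(\ph_{y'}-\ph_{2'})\quad(\gamma\neq0).
\end{array}
\]
Eliminate $1',2',z',y,y'$ and put $\lambda=\alpha\beta\gamma$. The law is
$u^2\sM$, where $\sM$ is the sum over $c,t,\lambda\in\FF$ of the circuits
\begin{gather*}
\ph_4-\ph_1=c(\ph_2-\ph_1),\\
\ph_4-\ph_z=t(\ph_2-\ph_z),\qquad \ph_3-\ph_z=\lambda(\ph_1-\ph_z).
\end{gather*}
If $t=1$, this circuit is regular exactly when $c\neq1$ and $\lambda\neq1$,
and its relation is then $[\ph_1=\ph_2=\ph_4]$. If $t\neq1$, it is regular
with relation $[b,c]$, where
\[
b=(1-\lambda)\zeta,\qquad \zeta=\frac{c-t}{1-t}.
\]
For $c=1$ we have $\zeta=1$, so every $b$ occurs $q-1$ times. For $c\neq1$,
$\zeta$ takes each value other than $1$ once. So every $b$ occurs $q-2$
times, and $b=0$ occurs $q$ more times. Altogether
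\[
\sM=(q-2)\sU+\sH'+q\,\sH-q\,[0,1]+u^2\,[\ph_1=\ph_2=\ph_4].
\]
Since $[0,1]=\sX$, and all the other laws in this identity are planar, so is
$\sX$.
\end{proof}

\begin{lemma}\label{staudt}
For every scheme $V$ of finite type over $\ZZ$, the number $|V(\FF_q)|$ is a
combination of values of closed circuits, not necessarily planar, made of
elements $\sS$ and $\Pi$.
\end{lemma}

\begin{proof}
Since $V$ is a finite disjoint union of affine locally closed subschemes, we
may assume it is affine. After adding variables, it is defined by equations
of the forms $\xi_k=\xi_i\xi_j$, $\xi_k=\xi_i+\xi_j$ and $\xi_k=1$.

We denote a vertex and its potential by the same symbol. Start with a vertex
$0$, whose potential we set to zero, and two vertices $e_1,e_2$. An element
$\Pi$ allows us to adjoin a new vertex $y+a(x-x')$, where $y,x,x'$ are earlier
vertices and $a$ is a new parameter. For each variable, adjoin
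$x_i=\xi_ie_1$ and $y_i=\eta_ie_2$, with parameters $\xi_i,\eta_i$. We now
list differences of two vertices, which we call \emph{tests}. Each bracketed
expression is a new vertex, and the parameters $a,a',b$ are new each time.
\begin{itemize}
\item For each $i$, the test $\{y_i+a(e_1-e_2)\}-x_i$.
\item For each equation $\xi_k=\xi_i\xi_j$, the test $\{y_j+a(x_i-e_2)\}-x_k$.
\item For each equation $\xi_k=\xi_i+\xi_j$, put $w=\{x_i+be_2\}$ and take the
tests $\{y_j+ae_1\}-w$ and $\{w+a'(e_1-e_2)\}-x_k$.
\item For each equation $\xi_k=1$, the test $e_1-x_k$.
\end{itemize}
The tests $d_1,\ldots,d_m$ are linear forms in $e=(e_1,e_2)$. Write $d=Me$,
where the $m\times2$ matrix $M$ depends on the parameters. The tests of the
first kind vanish identically in $e$ if and only if $\eta_i=a=\xi_i$. Given
this, each further item vanishes identically if and only if its equation
holds and its own parameters take uniquely determined values. So $|V(\FF_q)|$
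is the number of choices of the parameters for which $M=0$.

A chain of $m$ elements $\Pi$ followed by a short imposes an equation
$e_i=\sum_lF_{il}d_l$, with new parameters $F_{il}$. We use this to close the
circuit in three ways. In each of them there is one equation for each vertex
other than $0$. Let $r$ be the rank of $M$.

First impose this equation for $i=1$ and $i=2$. The circuit is regular if and
only if $\det(1-FM)\neq0$. This holds for $q^{2m}f(r)$ matrices $F$, where
\[
f(0)=1,\qquad f(1)=1-q^{-1},\qquad f(2)=(1-q^{-1})(1-q^{-2}).
\]
Next impose it for $i=1$, together with $e_2=ae_1$ for a new parameter $a$.
Finally impose it for $i=2$, together with $e_1=0$. In these last two
circuits, $e$ is restricted to each of the $q+1$ lines of $\FF^2$ in turn.
For a given line, the number of regular choices of $F$ is $q^m$ if $M$
vanishes on the line, and $q^m(1-q^{-1})$ otherwise. The total is $q^mg(r)$,
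where
\[
g(0)=q+1,\qquad g(1)=q,\qquad g(2)=q-q^{-1}.
\]
Now $q^2f(r)-u\,g(r)$ equals $1$ for $r=0$ and vanishes for $r=1,2$. Summing
over the parameters of $M$ proves the lemma.
\end{proof}

A \emph{marked graph} is a connected planar graph of maximum degree at most
three, in which some vertices of degree three are marked. Its value is that
of the circuit with $\sE$ on each edge and a transformer in place of each
marked vertex.

\begin{lemma}\label{marked}
For every scheme $V$ of finite type over $\ZZ$, the number $|V(\FF_q)|$ is a
combination of values of marked graphs.
\end{lemma}

\begin{proof}
Draw the circuits of Lemma~\ref{staudt} in the plane, using shorts to join
elements to vertices, so that only shorts cross. Each crossing is an element
$\sX$. By Lemma~\ref{crossing}, $|V(\FF_q)|$ is a combination of values of
closed planar circuits $\mathcal C$ made of shorts and transformers. By
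Proposition~\ref{constr} the value of $\mathcal C$ is zero unless it is
connected and has one element fewer than it has vertices. Assume this.

Replace each vertex of $\mathcal C$ by a path of edges, with one vertex for
each terminal attached there. Replace each short by an edge, and give each
transformer three legs. The result is a marked graph $H$. We claim that its
value is $q^{|E(H)|}$ times that of $\mathcal C$.

Fix a term of $\mathcal C$ and fix arbitrary resistances on $H$. If the term
is not regular, its equations have a nonconstant solution, as there is one
equation fewer than there are vertices. With zero currents, this is also a
solution of $H$. Suppose the term is regular, and take a solution of $H$. The
currents through the former elements of $\mathcal C$ define a linear
combination of their equations. Summing the conservation of current along
each path shows that this combination vanishes. The equations being
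independent, these currents are zero, and hence so are the currents in the
paths. The resistances then play no role, and the potential is constant. This
proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{planar}]
In a marked graph built in the last proof, every transformer has three legs.
Replace it by $u^{-1}\Delta-q^2\sJ$, using Proposition~\ref{startri}. Every
resulting term is a planar graph of maximum degree at most three.
\end{proof}

\noindent{\bf Remark.} A minor-closed class of unbounded treewidth contains
all planar graphs~\cite{RS}. So every such class is universal.

\section{A universality theorem for planar $\phi^4$ graphs}

Let $h$ denote the first Betti number. A connected graph $G$ is
\emph{primitive divergent} if $|E(G)|=2h(G)$, and $|E(G')|>2h(G')$ for every
subgraph $G'$ whose edge set is a nonempty proper subset of $E(G)$. It is a
\emph{primitive $\phi^4$ graph} if moreover its degrees are at most four.

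\begin{theor}\label{main}
There is a nonzero polynomial $P\in\ZZ[q]$ such that the planar primitive
$\phi^4$ graphs are universal with denominator $P$.
\end{theor}

All our graphs will come from one construction. Call a simple $3$-connected
plane graph $\Ga$ a \emph{polyhedron}. Its \emph{medial graph} $\Med(\Ga)$ is
plane and $4$-regular. It has a vertex for each edge of $\Ga$, and an edge for
each \emph{angle} of $\Ga$, that is, each pair of consecutive edges around a
vertex. Thus a vertex of $\Ga$ of degree $d$ contributes a cycle of length
$d$, and a cubic vertex contributes a triangle.

\begin{lemma}\label{medial}
If $\Ga$ is a polyhedron and $\varepsilon$ is one of its edges, then
$G=\Med(\Ga)-\varepsilon$ is a planar primitive $\phi^4$ graph.
\end{lemma}

\begin{proof}
Split the edges of $\Ga$ into two sets with at least two members each. Since
$\Ga$ is simple, each set covers at least three vertices. Since $\Ga$ is
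$3$-connected, at least three vertices are then covered by both sets. Each of
them contributes at least two edges to the corresponding cut of $\Med(\Ga)$,
which therefore has size at least six.

If $G$ has $n$ vertices it has $2n-2$ edges. By what precedes, any $n'$ of
its vertices, with $2\le n'<n$, span at most $(4n'-6)/2=2n'-3$ edges. It
follows that $G$ is connected and primitive divergent. This is the usual
completion argument of~\cite{Census}.
\end{proof}

We will use the following standard fact~\cite{BG}. Take two points on the
boundary of a face of a polyhedron, each either a vertex or an interior point
of an edge, and not lying on a common edge. Joining them by a new edge across
the face gives a polyhedron. In particular so does \emph{truncation}, the
replacement of a cubic vertex by a triangle.

Consider a cubic vertex of $\Ga$ with edges $1,2,3$, and its triangle in
$\Med(\Ga)$. Suppose that the corner $3$ is \emph{loose}, meaning that
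nothing else is attached to it. Then the triangle acts between $1$ and $2$ as
$\sE\parallel(\sE\cdot\sE)=q\sD$. If instead the corner $3$ is deleted, the
triangle acts as $\sE$. For a two-terminal law $A$, let $\Om A$ be the law of
the following circuit: two triangles $1ac$ and $2bc$ share the vertex $c$,
and $A$ joins $a$ to $b$. If we truncate our vertex $j$ times, always at the
end of the edge $3$, the two laws above become $q\,\Om^j\sD$ and $\Om^j\sE$.

\begin{lemma}\label{krylov}
There is a nonzero $P\in\ZZ[q]$, divisible by $q(q-1)(q-2)$, such that each of
$\sE,\sS,\sO$ is a combination of $\sD,\Om\sD,\Om^2\sD$, and also a
combination of $\sE,\Om\sE,\Om^2\sE$.
\end{lemma}

\begin{proof}
By Proposition~\ref{twoterm}, $\Om$ acts on the span of $\sE,\sS,\sO$. Let
$\langle A,A'\rangle$ be the value of the closed circuit made of $A$ and $A'$
in parallel. In the basis $\sE,\sS,\sO$, its matrix is
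\[
Q=\begin{pmatrix}qu&u&q\\ u&0&1\\ q&1&0\end{pmatrix},\qquad \det Q=qu .
\]
We claim that the matrix of $\langle\Om A,A'\rangle$ is $q^2uR$, where
\[
R=\begin{pmatrix}
u(q^4+q^3+q^2-2q+1)&q^4-q^2-2q+2&q^2(q^2-1)\\
q^4-q^2-2q+2&q^3-3q+1&q(q^2-2)\\
q^2(q^2-1)&q(q^2-2)&q^2u
\end{pmatrix}.
\]
The circuit in question is the wheel $W_4$ with four spokes, with $A$ and
$A'$ on two opposite edges of the rim. So the matrix is symmetric. From
(\ref{serpar}) we get
\[
\sD\cdot\sD=q^2(q-2)\sE+q^2\sS+2qu^2\sO,
\]
whose pairings with $\sE,\sS,\sO$ are $q^2u(q^2-1)$, $qu(q^2-2)$ and
$q^2u^2$. The last row follows from $\Om\sO=q^2\,\sD\cdot\sD$, and the central
entry from $\langle\Om\sS,\sS\rangle=\langle\sD\cdot\sD,\sD\rangle$.

For three-terminal laws, let $(Z,Z')$ be the value obtained by joining the two
terminals $1$ by an edge, doing the same for the terminals $2$, and
identifying the terminals $3$. Then
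\begin{gather*}
(\sJ,\sJ)=u^2,\qquad(\sJ,\sY)=q^2u,\qquad(\sY,\sY)=q^3u,\\
(\sJ,\sT)=qu(q+1),\qquad(\sY,\sT)=q^2u(q+1),\qquad(\sT,\sT)=q^3(q+1).
\end{gather*}
The first line follows from (\ref{serpar}). In the second line, a term $a$ of
$\sT$ facing a junction through resistances $r_k$ is regular if and only if
$\sum r_ka_k^2\neq0$, and two terms facing each other are regular if and only
if they are distinct. Now (\ref{st2}) gives
\begin{align*}
N_{K_4}&=(\Delta,\sY)=q^2u(q^3-1),\\
N_{W_4}&=(\Delta,\Delta)=q^2u^2(q^4+q^3+q^2-2q+1).
\end{align*}
The second number is $\langle\Om\sE,\sE\rangle$. Finally,
$\langle\Om\sS,\sE\rangle$ is the value of $K_4$ with one edge doubled.
Expanding $\sD$, it equals
\[
(q-2)N_{K_4}+q\,\langle\sD\cdot\sD,\sE\rangle+u\,q^4u
=q^2u(q^4-q^2-2q+2).
\]
This proves the claim.

The matrix of $\Om$ is thus $q^2uQ^{-1}R$, and has entries in $\ZZ[q]$. At
$q=-1$ one finds
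\[
\det(R-tQ)=-2t^3+5t^2+38t+88\equiv3(t^3+t+1)\pmod 5 .
\]
This cubic has no root modulo $5$, hence no rational root. As its leading
coefficient is nonzero, $\det(R-tQ)$ has no root in $\QQ(q)$, and so is
irreducible over that field. Therefore every nonzero vector is cyclic for
$\Om$. Take for $P$ the product of $q(q-1)(q-2)$ and the two determinants
$\det(\sD,\Om\sD,\Om^2\sD)$ and $\det(\sE,\Om\sE,\Om^2\sE)$.
\end{proof}

We fix this $P$. The lemma says that a cubic vertex with a loose or deleted
corner can imitate any two-terminal law. If it imitates a gap, it leaves its
two other corners loose, and the process can go on from there. The next
definition records the faces which this process has reached.

\begin{defin}
A \emph{blueprint} is a polyhedron $\Ga$ with the following data.
\begin{itemize}
\item A list $f_1,\ldots,f_k$ of distinct faces, called \emph{active}, with
$k\geq1$.
\item A label $\sE$, $\sS$ or $\sO$ on each edge. An edge which borders no
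active face has label $\sS$. For $j\geq2$, the face $f_j$ shares with some
$f_i$, $i<j$, an edge whose label is not $\sS$.
\item A set of angles, called \emph{opened}, each lying in an active face.
\end{itemize}
Its circuit has a vertex for each half-edge of $\Ga$. The two halves of an
edge are joined by its label, and each angle which is not opened is an edge
$\sE$.
\end{defin}

If all labels are $\sS$ and no angle is opened, this circuit is $\Med(\Ga)$.
We also allow, for the moment, blueprints with \emph{special} vertices. Let
$\sW$ be the three-terminal constraint $[\ph_1=\ph_2]$, in which terminal $3$
carries no current. A special vertex is a cubic vertex with edges $1,2,3$
whose triangle is replaced by one of $\sJ$, $\sT$, $\sW$. We require that the
edges $1$ and $2$ are not labelled $\sS$, that the angle between them lies in
an active face, and that no angle at this vertex is opened.

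\begin{lemma}\label{special}
The value of a blueprint with special vertices is a combination of values of
blueprints without special vertices and with the same number of active faces.
\end{lemma}

\begin{proof}
We remove one special vertex at a time. Let $f$ be the active face between its
edges $1$ and $2$. A label $A\in\{\sE,\sO\}$ satisfies $A=q^{-1}A\cdot\sE$, so
we may suppose that there are legs at terminals $1$ and $2$, and compute
modulo $\equiv$. Call a law \emph{attainable} if, with these legs, it is a
combination of configurations obtained from an ordinary cubic vertex by the
following moves: truncating, opening angles in $f$, labelling new edges along
$f$ by $\sE$, and replacing the leg at $2$ by $\sO$. These moves lead to
blueprints with the same active faces, and leave the other special vertices
admissible. (The last one changes the label $A$ to $A\cdot\sO$, a multiple of
$\sO$.) We must show that $\sJ$, $\sT$ and $\sW$ are attainable.

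The law $\Delta$ is attainable. Opening the angle in $f$ gives $q^2\sJ$, so
$\sJ$ is attainable. Let $\sK$ be the law in which $\sD$ joins $1$ to $3$ and
terminal $2$ carries no current. It is attainable, by replacing the leg of
$\Delta$ at $2$ by $\sO$.

Given a law $Z$, truncate the vertex and label by $\sE$ the new edge along
$f$. Put $\sJ$ at the end of edge $1$, put $Z$ at the end of edge $2$, and
leave the third new vertex ordinary. Call the resulting law $Z^+$.
Explicitly, an edge joins terminal $1$ to the first terminal of $Z$, the
second terminal of $Z$ is terminal $2$, and its third terminal is a vertex
$v$ which forms a triangle with $1$ and $3$. If $Z$ is attainable, so is
$Z^+$.

Let
\[
\sB=(q-2)\sY+q\sJ+u\sW
\]
be the law in which $1$ and $2$ are shorted and joined to $3$ by $\sD$. The
circuit $\sJ^+$ is a triangle with its side $12$ doubled, so
\[
\sJ^+\equiv(q-2)\Delta+q\sB+uq^2\sJ .
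\]
Hence $\sB$ is attainable, and so is $Z_0=(q-2)\sY+u\sW$. In $\sW^+$ the
vertex $v$ has degree two, which gives
\[
\sW^+\equiv q^2\sB .
\]
We claim that
\begin{equation}
\sY^+\equiv u\,(q\sB+u\Delta+uq\sY+q^2\sJ+\sK).
\label{Yplus}
\end{equation}
The circuit $\sY^+$ consists of the triangle on $2,v,1$ and the edges $v3$ and
$13$. There is a leg at $2$, and the edge $v3$ is a leg at $v$. So we may
apply (\ref{st2}) to this triangle. The term $\sJ$ gives $\sB$, and the term
$\sY$ gives $\Delta$. In $\sT$, the constraint $[\ph_1=\ph_v]$ gives $\sK$.
The other constraints are $[\ph_2=\rho\ph_v+(1-\rho)\ph_1]$ with
$\rho\in\FF$. Let $x,x'$ be the resistances of $v3$ and $13$, and
$\iota_2,\iota_3$ the currents entering at $2$ and $3$. The current from $v$
to $3$ is $\rho\iota_2$, so the circuit is regular and
\begin{align*}
\ph_3-\ph_1&=x'\iota_3+\rho x'\iota_2,\\
\ph_2-\ph_1&=\rho x'\iota_3+\rho^2(x+x')\iota_2 .
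\end{align*}
This is a star whose resistance at terminal $3$ is $(1-\rho)x'$. Summing over
$x,x'$ and $\rho$ gives $uq\sY+q^2\sJ$, which proves (\ref{Yplus}).

It follows that the attainable law $Z_0^+=(q-2)\sY^++u\sW^+$ is equivalent to
$(q-2)u^2q\,\sY$ plus an attainable law. So $\sY$ is attainable. Then so is
$\sW$, by the definition of $Z_0$, and so is $\sT$, by (\ref{st2}).
\end{proof}

\begin{lemma}\label{faces}
The value of any blueprint is a combination of numbers $N_G(q)$, where the
graphs $G$ are of the form $\Med(\Ga)-\varepsilon$ with $\Ga$ a polyhedron.
\end{lemma}

\begin{proof}
We use induction on the number $k$ of active faces. By Lemma~\ref{special} we
may assume that there is no special vertex. We will fill in the face $f=f_k$.
If $k\geq2$, choose an edge $e$ which $f$ shares with an earlier active face
and whose label is not $\sS$.

\smallskip\noindent\emph{The new polyhedron.}
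Subdivide each edge of $f$ by a new vertex. In each opened angle of $f$, at a
vertex $n$ say, add a triangle $ncc'$ with two new vertices $c,c'$. Draw a
cycle $C$ inside $f$, and join its vertices, in order, to the new vertices by
one \emph{spoke} each. All new vertices are now cubic.

The result is a polyhedron, because it can be built by the operation recalled
after Lemma~\ref{medial}. First join the midpoints of two edges of $f$, join
the midpoint of this chord to the midpoint of a third edge, and truncate the
central vertex. This creates $C$ with three spokes. Then add the spokes to
the other edges of $f$. For an opened angle at $n$, join $n$ to two
consecutive new points of $C$, and join the midpoints $c,c'$ of these two
edges.

\smallskip\noindent\emph{Rewriting the circuit.}
We first describe the given circuit on the new polyhedron, without using $C$
or the spokes. If $k\geq2$, put a short at the vertex subdividing $e$, give
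one half of $e$ the label of $e$, and give the other half the label $\sE$.
This multiplies the value by $q$. At the vertex subdividing any other edge of
$f$, put the label of that edge as a two-terminal law, and label both halves
by $\sS$. All other new edges are labelled $\sS$.

An opened angle of $f$ has been divided into three angles, which we leave
unopened. At $c'$ we put a short, and at $c$ the law
\[
A_0=u^{-1}\bigl(\sE-(q-2)\sO-qu^{-1}\sS\bigr).
\]
By (\ref{serpar}) we have $\sE\parallel A_0=\sO$. So the three angles
together act as $\sE\cdot(\sE\parallel A_0)\cdot\sE=q^2\sO$, and the value is
multiplied by $q^2$.

\smallskip\noindent\emph{Restoring the triangles.}
Consider the new vertices outside $C$, other than the one on $e$. By
Lemma~\ref{krylov}, the two-terminal law at each of them is a combination of
the medial graphs of its truncations, with the spoke as a loose corner. Make
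these substitutions, and consider one term. The spokes of these vertices are
now vertices of the circuit. Let $n_1,\ldots,n_m$ be the vertices of $C$ in
order; we have $m\geq3$.

Suppose $k\geq2$, and let $n_1$ be the vertex whose spoke goes to $e$. Add the
triangle of $n_m$. It meets the circuit only at its spoke, so the value is
multiplied by $q^2u$. Now take $j=m-1,m-2,\ldots,2$ in turn. Two of the three
corners at $n_j$ are already in the circuit, namely the spoke and
$n_jn_{j+1}$. At present $n_j$ contributes a gap between them. By
Lemma~\ref{krylov}, this gap is a combination of the medial graphs of the
truncations of $n_j$, with $n_{j-1}n_j$ as a loose corner. We substitute this
combination. Finally do the same at $n_1$, between the corners $n_mn_1$ and
$n_1n_2$, with the spoke as the loose corner. That this corner is loose means
precisely that the vertex on $e$ carries the law $\sW$.

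Each term is now a blueprint with active faces $f_1,\ldots,f_{k-1}$ and one
special vertex, the one on $e$. Indeed, every edge not labelled $\sS$ and
every opened angle belongs to one of these faces, and the edges which these
faces share with one another have kept their labels. The induction hypothesis
applies.

Suppose now $k=1$, and let $\varepsilon=n_mn_1$. Add the triangle of
$n_{m-1}$, which multiplies the value by $q^2u$, and treat
$n_{m-2},\ldots,n_2$ as before. At each of $n_1$ and $n_m$, the two corners
other than $\varepsilon$ are then in the circuit, with a gap between them. By
the second half of Lemma~\ref{krylov}, this gap is a combination of the medial
graphs of the truncations of that vertex, with the corner $\varepsilon$
deleted. In each resulting term all labels are $\sS$ and no angle is opened.
So it is of the form $\Med(\Ga)-\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
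By Lemmas~\ref{marked}, \ref{medial} and~\ref{faces}, it is enough to show
that the value of a marked graph $H$ is, up to a power of $q$, that of a
blueprint.

Take a simple subdivision of $H$, extend it to a plane triangulation with at
least four vertices, and replace each vertex of the triangulation by a cycle.
This gives a cubic polyhedron $\Ga$ which has $H$ as a minor. As the degrees
of $H$ are at most three, $\Ga$ contains a subdivision of $H$. Extend this
subdivision, by attaching trees, to a spanning subgraph $H'$ of $\Ga$. Label
the edges of $H'$ by $\sE$ and the other edges by $\sO$. Make every face
active, ordering the faces so that each one after the first is adjacent to an
earlier one. Make every vertex special, with law $\sT$ at the marked vertices
and $\sJ$ elsewhere. This is a blueprint. Subdividing an edge and attaching a
pendant edge both multiply a value by $q$, so its value is that of $H$ times
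a power of $q$.
\end{proof}

Theorem~\ref{main} is about linear combinations, but it has a consequence for
individual graphs. Let $Y_G$ be the variety $\{\Psi_G\neq0\}$ over $\QQ$.

\begin{corol}
Let $Z$ be a smooth projective variety over $\QQ$, and let $\rho$ be an
irreducible constituent of the Galois representation
$H^i(Z_{\overline\QQ},\overline\QQ_\ell)$. Then there is a planar primitive
$\phi^4$ graph $G$ such that some Tate twist of $\rho$ is a constituent of
$H^*_c((Y_G)_{\overline\QQ},\overline\QQ_\ell)$.
\end{corol}

\begin{proof}
Consider the Grothendieck group of $\ell$-adic Galois representations
unramified at almost all primes, and let $q$ act on it as the twist by
$\overline\QQ_\ell(-1)$. It is a free $\ZZ[q^{\pm1}]$-module, with a basis
given by the irreducible representations up to twist. Apply
Theorem~\ref{main} to a model of $Z$ over $\ZZ$. By the trace formula and
Chebotarev's theorem, the identity (\ref{universal}) holds in this module
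between the compactly supported Euler characteristics of $Z$ and of the
$Y_{G_j}$. The cohomology groups of $Z$ are pure of distinct weights, so they
do not cancel, and the coordinate of $\rho$ on the left-hand side is nonzero.
Hence it is nonzero for some $Y_{G_j}$.
\end{proof}

\noindent{\bf Remark.} For example, the first cohomology group of every
elliptic curve over $\QQ$ occurs in this way. This contrasts with the $c_2$
invariant, where the computations of~\cite{Modular,Geometries} found no
modular form of weight two in $\phi^4$ theory.

\end{document}
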